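\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\xX}{\mathbf{x}}
\newcommand{\hH}{\mathbf{H}}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\Ha}{\mathcal H^2}
\newcommand{\hr}{\hat\rho}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[Uniqueness of high multiplicity tangent flows]{A \L ojasiewicz inequality and uniqueness for high multiplicity tangent flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a \L ojasiewicz inequality for embedded surfaces of bounded genus in $\Real^3$ that are weakly close to an integer multiple of a closed, asymptotically conical or cylindrical self-shrinker. The multiplicity is arbitrary, the sheets may be joined by necks, and no curvature bound is assumed. As a consequence, such tangent flows are unique, and not only up to rotation. This holds at singular points and also at time $-\infty$, where higher multiplicity does occur. In particular, among embedded flows of finite entropy, every ancient flow of genus zero and every translator of finite genus has a unique tangent flow at $-\infty$.
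\end{abstract}
\maketitle

\section{Introduction}
A family of surfaces $M_t\subset\Real^3$ is a \emph{mean curvature flow} if its normal velocity equals its mean curvature vector $\hH$. We consider smooth, properly embedded flows, not necessarily compact or connected, whose slices $M=M_t$ satisfy
\begin{equation}\label{eq:class}
\mathrm{gen}(M)\le g\quad\mbox{and}\quad \Ha(M\cap B_r(x))\le\Lambda r^2\quad\mbox{for all }x\in\Real^3,\ r>0,
\end{equation}
with fixed $g$ and $\Lambda$. The second condition says that the entropy is finite. By Huisken's monotonicity formula \cite{Hu}, parabolic magnifications about a singular point subconverge to a flow that shrinks by homothety. If the flow is ancient, the same is true when it is viewed at larger and larger scales. The limits, considered for negative times, are the \emph{tangent flows} at the point and at $-\infty$, respectively. By the work of Ilmanen \cite{I}, whose argument applies in both cases, they have the form $m[\sqrt{-t}\,\Sigma]$. Here $\Sigma$ is a smooth properly embedded self-shrinker of genus at most $g$, and the integer $m\geq1$ is the \emph{multiplicity}.

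We show that, for any multiplicity, the limit does not depend on the sequence of scales.

\begin{thm}\label{thm:main}
Let $M_t$ be a smooth, properly embedded mean curvature flow in $\Real^3$ satisfying \eqref{eq:class}. Let $m[\sqrt{-t}\,\Sigma]$ be a tangent flow at a singular point or, if the flow is ancient, at $-\infty$. If $\Sigma$ is closed, asymptotically conical or a round cylinder, then this is the only tangent flow there.
\end{thm}

Planes count as asymptotically conical. For two classes of flows the hypothesis on $\Sigma$ is automatic.

\begin{cor}\label{cor:main}
Let $M_t$ be a smooth, properly embedded ancient flow in $\Real^3$ satisfying \eqref{eq:class}. If it has genus zero, or if it moves by translation, then its tangent flow at $-\infty$ is unique.
\end{cor}

Theorem \ref{thm:main} follows from an inequality for a single surface. Let $\F$ denote Gaussian area, let $\phi=\hH+\frac12\xX^\perp$ be its negative gradient, and let $d_V$ be a metric for weak convergence. These are defined in Section \ref{sec:not}.

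\begin{thm}\label{thm:loj}
Let $\Sigma\subset\Real^3$ be a properly embedded self-shrinker that is closed, asymptotically conical or a round cylinder. There is an $\alpha=\alpha(\Sigma)\in(0,1)$ and, for each $m\ge1$, $g$ and $\Lambda$, there are $\beta>0$ and $C$ so that: if $M$ is a smooth properly embedded surface satisfying \eqref{eq:class} and $d_V([M],m[\Sigma])<\beta$, then
\[
\big|\F[M]-m\F[\Sigma]\big|\le C\Big(\int_M|\phi|^2e^{-\frac{|\xX|^2}4}\Big)^{\frac{1+\alpha}2}.
\]
For the cylinder one may take $\alpha=\frac12$.
\end{thm}

For $m=1$, uniqueness at a singular point was proved by Schulze \cite{Sch} for closed shrinkers, by Colding--Minicozzi \cite{CMUniq} for cylinders and by Chodosh--Schulze \cite{CS} for asymptotically conical shrinkers. All three proofs use a \L ojasiewicz inequality for a single smooth graph, following Simon \cite{Si83}. For $m>1$, Bernstein--Wang \cite{BW} combined \cite{I} with \cite{CIM} to show that multiples of planes, cylinders and spheres are unique up to rotation. Bamler--Kleiner \cite{BK} have since proved that $m=1$ at the singular points of closed embedded flows, and a recent preprint \cite{OAI} proves uniqueness at the first singular time of such flows for every $\Sigma$.

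The main content of Theorem \ref{thm:main} is therefore at $-\infty$, where higher multiplicity cannot be excluded. It occurs for the ancient pancakes \cite{XJW,BLT}, for the grim reaper cylinder and many other translators, and for the catenoid and the flows emerging from it \cite{MP}. Uniqueness at $-\infty$ with $m>1$ has been obtained in special situations, such as convex flows \cite{XJW}, translators contained in a slab \cite{GMM} and planar curves \cite{CSSZ}. We know of no earlier result for general embedded surfaces.

We do not obtain the statement for every shrinker. By Wang \cite{LW}, each end of a shrinker of finite topology is conical or cylindrical. Our theorems omit the shrinkers that have a cylindrical end but are not cylinders. Ilmanen has conjectured that there are none \cite{ILect}.

The proof of Theorem \ref{thm:loj} never writes $M$ as a graph and never resolves its necks. We compare $M$ with the nearest member $\Gamma$ of a finite dimensional family of smooth surfaces, and prove two estimates. First, $\F[M]-m\F[\Gamma]$ is almost quadratic in $\phi$, the $L^2$ distance from $M$ to $\Gamma$, and the failure of $\Gamma$ to be a shrinker. Second, the last two quantities are bounded linearly by $\phi$. The family comes from the reduction of Simon \cite{Si83}, in the conical setting of \cite{CS}. The first estimate uses a variant of Allard's strong constancy lemma \cite{Al}. The second is a quantitative form of the positive Jacobi field argument of Colding--Minicozzi \cite{CM}, and it is the only place where the genus bound and the disjointness of the sheets enter. A truncated $L^2$ distance is also used, for flows near a cylinder, by Sun--Wang--Xue \cite{SWX}.

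\section{Notation}\label{sec:not}
Let $\Phi=e^{-|\xX|^2/4}$. For a properly embedded surface $M$, let $[M]$ be its area measure and set
\[
\F[M]=\int_M\Phi,\qquad \|f\|^2=\int_M|f|^2\Phi,\qquad \phi=\hH+\frac{\xX^\perp}2 .
\]
Orthogonality, $L^2(\Phi)$ and $H^1(\Phi)$ refer to this weighted norm. On measures obeying the area bound in \eqref{eq:class}, weak convergence is metrized by
\[
d_V(\mu,\mu')=\sup\Big\{\int f\Phi\,d\mu-\int f\Phi\,d\mu' : |f|+|\nabla f|\le1\Big\}.
\]
For a vector field $Y$, put $\D Y=\Div_MY-\frac12\xX\cdot Y$. The first variation formula reads
\begin{equation}\label{eq:fv}
\int_M(\D Y)\,\Phi=-\int_M(\phi\cdot Y)\,\Phi .
\end{equation}
When $\|\phi\|<\infty$ and the area bound holds, it is valid whenever $Y$ and $\nabla Y$ have polynomial growth. Taking $Y=f^2\xX$ gives Ecker's inequality \cite{E}
\begin{equation}\label{eq:ecker}
\|f\xX\|^2\le C\big(\|f\|^2+\|\nabla f\|^2+\|f\phi\|^2\big).
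\end{equation}

Given a unit normal $\nu$, let $A=\nabla\nu$, $H=\mathrm{tr}\,A$ and $\psi=H-\frac12\xX\cdot\nu$, so that $\phi=-\psi\nu$. A \emph{self-shrinker} is a surface with $\psi=0$. Properly embedded self-shrinkers are connected. One is \emph{asymptotically conical} if $\lambda\Sigma$ converges as $\lambda\to0$, smoothly away from the origin and with multiplicity one, to a cone with smooth embedded link. In that case $|\nabla^jA|=O(|\xX|^{-1-j})$ for all $j$.

The linearization of $\psi$ at a shrinker is $-L$, where
\[
L=\Delta-\frac{\xX}2\cdot\nabla+|A|^2+\frac12 .
\]
From now on $\Sigma$ is as in Theorem \ref{thm:loj}, and $K=\{v\in L^2(\Phi):Lv=0\}$. As $|A|$ is bounded, a cutoff argument gives $K\subset H^1(\Phi)$. By \eqref{eq:ecker}, $H^1(\Phi)$ embeds compactly in $L^2(\Phi)$. Hence $K$ is finite dimensional, and $Lu=h\in L^2(\Phi)$ is solvable in $H^1(\Phi)$ exactly when $h\perp K$.

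We use the following facts about a smooth properly embedded surface $M\subset\Real^3$.
\begin{enumerate}[(a)]
\item There is a universal $c>0$ so that $r^{-2}\Ha(M\cap B_r(x))+\int_{M\cap B_r(x)}|\hH|^2\ge c$ for all $x\in M$. The same holds for the component of $M\cap B_r(x)$ through $x$; see \cite[\S1]{Si93}.
\item If \eqref{eq:class} holds, then $\int_{M\cap B_R}|A|^2\le C\big(\int_{M\cap B_{2R}}|\hH|^2+g+\Lambda\big)$. This is Ilmanen's local Gauss--Bonnet estimate \cite[Theorem 3]{I}.
\item There is an $\eps_1=\eps_1(\Lambda)>0$ so that, if the area bound in \eqref{eq:class} holds and $\int_{M\cap B_r(x)}|A|^2\le\eps_1$, then for some $r'\in[r/4,r/2]$ every component of $M\cap B_{r'}(x)$ has area at most $\frac32\pi r'^2$. This is a consequence of Simon's decomposition lemma \cite[Lemma 2.1]{Si93}; see also \cite{I}.
\item For compactly supported Lipschitz $f$, $\big(\int_Mf^2\big)^{1/2}\le C\int_M\big(|\nabla f|+|\hH||f|\big)$. This is the Michael--Simon inequality \cite{MS}.
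\end{enumerate}
Below, constants may depend on $\Sigma$, $m$, $g$ and $\Lambda$, and may change from line to line.

\section{A Family of Reference Surfaces}
We first record all that is needed about $\Sigma$.

\begin{prop}\label{prop:family}
There are a closed ball $\mathcal B\subset K$ centered at $0$, proper embeddings $X_a:\Sigma\to\Real^3$ for $a\in\mathcal B$, a continuous function $e:\mathcal B\to[0,\infty)$ with $e(0)=0$, and $\alpha\in(0,1)$ with the following properties. Here $X_0$ is the inclusion, $\Gamma_a=X_a(\Sigma)$, and $\psi_a$ is the function $\psi$ of $\Gamma_a$.
\begin{enumerate}
\item $\Gamma_a$ has a tubular neighborhood of width $1/C$ and satisfies $|A|+|\nabla A|+|\psi_a|\le C$. For $R\ge C$, the set $\Gamma_a\cap B_R$ is connected.
\item The map $a\mapsto X_a\in C^4_{loc}$ is $C^1$, with
\[
|\partial_aX_a(x)|\le C(1+|x|)^C,\qquad |x|\le C(1+|X_a(x)|).
\]
For $v\in K$ we have $\frac d{dt}\big|_{t=0}X_{tv}\cdot\nu=v$. Moreover, $\Sigma\subset\Gamma_a$ only if $a=0$.
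\item $|\psi_a|+|\nabla\psi_a|\le Ce(a)(1+|\xX|)^C$. If $a_i\to0$ and $e(a_i)>0$, then a subsequence of $e(a_i)^{-1}\psi_{a_i}\circ X_{a_i}$ converges locally uniformly to a function that is not orthogonal to $K$.
\item $|\F[\Gamma_a]-\F[\Sigma]|\le Ce(a)^{1+\alpha}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The cylinder.} In cylindrical coordinates, $K$ is spanned by $z^2-2$ and by $z\cos\theta$ and $z\sin\theta$. The last two are generated by rotations. Fix a cutoff function $\chi$ equal to $1$ near $0$. If $a$ is the sum of $t(z^2-2)$ and an infinitesimal rotation, let $\Gamma_a$ be the corresponding rotation of the surface of revolution with radius
\[
r=\sqrt2+t(z^2-2)\chi(|t|^{1/4}z),
\]
and put $e(a)=t^2$. Properties (1) and (2) are clear. Before rotating,
\[
\sqrt{1+r_z^2}\;\psi_a=\frac1r-\frac r2+\frac{zr_z}2-\frac{r_{zz}}{1+r_z^2}=\frac{t^2(z^2-2)^2}{2\sqrt2}+O\big(|t|^3(1+|z|)^C\big),
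\]
and likewise for the first derivative. The terms caused by $\chi$ belong to the remainder, because they are supported where $|t|z^4\ge1/C$. Since $\int(z^2-2)^3e^{-z^2/4}dz\ne0$, we obtain (3). The first variation formula gives $\partial_t\F[\Gamma_a]=O(t^2)$, and so (4) holds with $\alpha=\frac12$.

\emph{Closed and asymptotically conical shrinkers.} This case is essentially contained in \cite{Si83} and \cite{CS}. We give the argument in the form we need. Let $r=(1+|\xX|^2)^{1/2}$. Let $C^k_w$ be the space of functions with $|\nabla^ju|\le Cr^{w-j}$ for $j\le k$, and with the corresponding scale invariant bound on the $\frac12$-H\"older seminorm of $\nabla^ku$. Define the Banach spaces
\[
\mathcal Y=C^3_{-1},\qquad\mathcal X=\{u\in C^5_1:\xX\cdot\nabla u-u\in\mathcal Y\}.
\]
Then $L:\mathcal X\to\mathcal Y$ is bounded. We claim that if $u\in H^1(\Phi)$ and $Lu=h\in\mathcal Y$, then $u\in\mathcal X$. For closed $\Sigma$ this is Schauder theory, so assume that $\Sigma$ has ends.

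As $L|\xX|=O(|\xX|^{-1})$, we have $L(|\xX|-1)\le-\frac14$ outside a large ball. By \eqref{eq:ecker}, $-L$ is coercive on functions supported outside a large ball. Testing with $(\pm u-C(|\xX|-1))_+$ therefore gives $|u|\le Cr$. Next, the function $U(x,t)=\sqrt{-t}\,u(x/\sqrt{-t})$ on the flow $\sqrt{-t}\,\Sigma$ satisfies
\[
(\partial_t-\Delta-|A|^2)U=-(-t)^{-1/2}h(x/\sqrt{-t}).
\]
On $\{\frac12<|x|<4\}$, uniformly in $t\in[-1,0)$, the flow is smooth, $U$ is bounded, and the right side is bounded in the spatial $C^{3,1/2}$ norm. The interior Schauder estimates in the space variables \cite{Br} bound $U(\cdot,t)$ in $C^{5,1/2}$ on $\{1<|x|<2\}$ for $t\in[-\frac12,0)$. This says that $u\in C^5_1$. The equation then gives $\xX\cdot\nabla u-u\in\mathcal Y$, proving the claim. Thus $K\subset\mathcal X$ and $L(\mathcal X)=\mathcal Y\cap K^\perp$.

For small $u\in\mathcal X$, let $\Psi(u)$ be the function $\psi$ of the normal graph of $u$, pulled back to $\Sigma$. With $W=(1+|(1+uA)^{-1}\nabla u|^2)^{1/2}$, the quantity $\xX\cdot\nu$ of the graph equals
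\[
W^{-1}\Big(2H+(u-\xX\cdot\nabla u)+2u\,\big\langle\nabla H,(1+uA)^{-1}\nabla u\big\rangle\Big).
\]
Here we used $\xX\cdot\nu=2H$ and $A\xX^\top=2\nabla H$ on $\Sigma$. Each term lies in $\mathcal Y$ and depends analytically on $u$, and the same is true of the mean curvature of the graph. So $\Psi:\mathcal X\to\mathcal Y$ is analytic near $0$.

Choose a smooth compactly supported $\chi\ge0$ with $\int\chi b^2\Phi>0$ for all nonzero $b\in K$, and let $\Pi$ be the orthogonal projection onto $K$. The map $(u,b)\mapsto(\Psi(u)-\chi b,\Pi u)$ from $\mathcal X\times K$ to $\mathcal Y\times K$ has invertible derivative at $0$. Hence there are analytic maps $a\mapsto u_a,b_a$ with
\[
\Psi(u_a)=\chi b_a,\qquad\Pi u_a=a,\qquad u_a=a+O(|a|^2).
\]
Set $X_a=\xX+u_a\nu$ and $e(a)=\|b_a\|$. For small $\mathcal B$, properties (1), (2) and (3) follow. The function $f(a)=\F[\Gamma_a]$ is analytic, because its integrand extends to small complex $u\in\mathcal X$ with a Gaussian bound. By the first variation formula, $|\nabla f|\le Ce$. The classical \L ojasiewicz inequality \cite{Lo} gives $|f-f(0)|\le C|\nabla f|^{1+\alpha}$ near $0$ for some $\alpha\in(0,1)$, and this is (4).
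\end{proof}

\section{An Area Estimate for Several Sheets}
Fix $\Gamma=\Gamma_a$ and a smooth properly embedded surface $M$ satisfying \eqref{eq:class} and $\|\phi\|<\infty$. Let $\sigma>0$ be small, depending only on $\Sigma$, so that $\T=\{\dist(\cdot,\Gamma)<2\sigma\}$ is a tubular neighborhood. On $\T$, let $\rho$ be the signed distance to $\Gamma$, let $\pi$ be the nearest point projection, and let $\nu=\nabla\rho$. Objects on $\Gamma$ are extended to $\T$ by composing with $\pi$. In this section $A$, $H$ and $\psi$ belong to $\Gamma$, while $\phi$, $\D$ and $\|\cdot\|$ belong to $M$.

Set $\hr=\min\{\dist(\cdot,\Gamma),\sigma\}$ and $\tau=|\nabla_M\rho|$, and define
\begin{gather*}
Q=\hr^2+|\nabla_M\hr|^2+|\phi|^2+1_\T\,(\psi^2+|\nabla\psi|^2),\\
\eta=\|\hr\|+\|\phi\|+e(a).
\end{gather*}
Note that $Q\ge\sigma^2$ where $\hr=\sigma$, and so $\rho^2+\tau^2\le CQ$ almost everywhere on $M\cap\T$.

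We have $\Delta\rho=H-|A|^2\rho+O(\rho^2)$, $\nabla^2\rho(\nu,\cdot)=0$ and $x\cdot\nu=\pi(x)\cdot\nu+\rho$. Therefore, on $M\cap\T$,
\begin{equation}\label{eq:Dnu}
\D\nu=\psi-\big(|A|^2+\tfrac12\big)\rho+O(\rho^2+\tau^2),
\end{equation}
with a constant that is independent of $\sigma$ and of the point.

\begin{lem}\label{lem:energy}
We have $\int_MQ\,\Phi+\|\hr\,\xX\|^2\le C\eta^2$.
\end{lem}
\begin{proof}
Proposition \ref{prop:family}(3) and the area bound give $\int_{M\cap\T}(\psi^2+|\nabla\psi|^2)\Phi\le Ce(a)^2$. Let $\zeta$ be a cutoff function equal to $1$ on $[-\sigma,\sigma]$ and supported in $(-2\sigma,2\sigma)$. Apply \eqref{eq:fv} to $Y=\rho\,\zeta(\rho)\nu$. Where $|\rho|<\sigma$, \eqref{eq:Dnu} gives
\[
\D Y=\tau^2+\rho\,\D\nu\ge\tfrac12\tau^2-C\rho^2-|\rho\psi|,
\]
provided $\sigma$ was chosen small. Elsewhere $|\D Y|\le C\le C\hr^2$. Hence $\|\nabla_M\hr\|^2\le C\eta^2$. Finally, apply \eqref{eq:ecker} to $f=\hr$ and use $\hr\le\sigma$.
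\end{proof}

Let $U\subset\Gamma$ be open and let $D$ be a union of components of $M\cap\pi^{-1}(U)$. Its \emph{counting function} is
\[
N_D(p)=\#\{x\in D:\pi(x)=p,\ |\rho(x)|<\sigma\},\qquad p\in U.
\]
We write $N$ when $U=\Gamma$ and $D=M\cap\T$. The next lemma says that $N_D$ is constant up to errors that are quadratic.

\begin{lem}\label{lem:count}
For bounded functions $\xi$ on $U$ and compactly supported $C^1$ tangent vector fields $Y$ on $U$,
\begin{align}
\Big|\int_U\xi N_D\,\Phi-\int_D\xi\,\Phi\Big|&\le C\int_D|\xi|\,Q\,\Phi,\label{eq:N1}\\
\Big|\int_UN_D\Div_\Gamma Y\Big|&\le C\int_D\big((1+|\xX|)|Y|+|\nabla Y|\big)\,Q.\label{eq:N2}
\end{align}
\end{lem}
\begin{proof}
Let $x\in D$ and $p=\pi(x)$. The Jacobian of $\pi|_M$ at $x$ is $J=\sqrt{1-\tau^2}/\det(1+\rho A)$. Also $|x|^2=|p|^2+2\rho\,p\cdot\nu+\rho^2$, and $p\cdot\nu=2(H-\psi)$ is bounded. Therefore $\Phi(x)$ and $\Phi(p)$ are comparable, and
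\[
\Phi(p)J=\big(1-\rho\psi+O(\rho^2+\tau^2)\big)\Phi(x).
\]
The area formula gives \eqref{eq:N1}.

Let $Z=Y/\Phi$ on $U$, and let $\tilde Z=(1+\rho A)Z$ on $\pi^{-1}(U)$. In the coordinates $(p,\rho)$, the field $\tilde Z$ is independent of $\rho$ and has no $\rho$ component. Its Euclidean divergence is thus
\[
\Div_\Gamma Z+Z\cdot\nabla\log\det(1+\rho A)=\Div_\Gamma Z+\rho\,Z\cdot\nabla H+O(\rho^2|Z|).
\]
The Lie derivative of the Euclidean metric along $\tilde Z$ has no $d\rho$ components. So $\Div_M\tilde Z$ differs from the Euclidean divergence by $O(\tau^2(|Z|+|\nabla Z|))$. Differentiating the formula for $|x|^2$ gives $x\cdot\tilde Z=p\cdot Z+\rho\,Z\cdot\nabla(p\cdot\nu)$. Altogether,
\[
\D\tilde Z=\Div_\Gamma Z-\tfrac12p\cdot Z+\rho\,Z\cdot\nabla\psi+O\big((\rho^2+\tau^2)(|Z|+|\nabla Z|)\big).
\]
Since $\phi$ is normal to $M$ and $\tilde Z\perp\nu$, we also have $|\phi\cdot\tilde Z|\le C|\phi|\tau|Z|$.

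Now apply \eqref{eq:fv} on $D$ to $\zeta(\rho)\tilde Z$, and recall that $Q\ge\sigma^2$ where $\zeta(\rho)\ne1$. With $\xi=\Div_\Gamma Z-\frac12p\cdot Z=\Phi^{-1}\Div_\Gamma Y$, we obtain
\[
\Big|\int_D\xi\,\Phi\Big|\le C\int_D\big((1+|\xX|)|Z|+|\nabla Z|\big)Q\,\Phi .
\]
Together with \eqref{eq:N1}, this gives \eqref{eq:N2}.
\end{proof}

The following variant of Allard's constancy lemma \cite{Al} uses integrality to give a linear bound. Let $I_r=(-r,r)^2$.

\begin{lem}\label{lem:integer}
Let $N:I_4\to\{0,1,2,\dots\}$ be measurable with $\int N\le C_0$. Let $\lambda$ be a measure of total mass $|\lambda|$ such that
\[
\Big|\int N\Div Y\Big|\le\int(|Y|+|\nabla Y|)\,d\lambda\qquad\mbox{for all }Y\in C^1_c(I_4;\Real^2).
\]
Then $\int_{I_1}|N-k|\le C(C_0)|\lambda|$ for some integer $k$.
\end{lem}
\begin{proof}
Fix $\omega\in C_c^\infty(I_1)$ with $\omega\ge0$ and $\int\omega=1$, and let $c=\int N\omega$. For $\xi\in C^1_c(I_4)$, iterated integration produces $Y\in C_c^1(I_4;\Real^2)$ with $\Div Y=\xi-\omega\int\xi$ and $|Y|_{C^1}\le C|\xi|_{C^1}$. Hence
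\begin{equation}\label{eq:weak}
\Big|\int(N-c)\,\xi\Big|\le C|\lambda||\xi|_{C^1}.
\end{equation}
Let $\chi\in C_c^\infty(I_4)$ equal $1$ on $I_3$. By hypothesis and the Riesz representation theorem,
\[
\nabla\big(\chi(N-c)\big)=\Div P+G+(N-c)\nabla\chi,
\]
where $P$ and $G$ are compactly supported measures, with values in matrices and vectors, of total variation at most $C|\lambda|$. Apply $\Delta^{-1}\Div$ and restrict to $I_2$. The last term contributes a function bounded by $C|\lambda|$, by \eqref{eq:weak}. The middle term contributes at most $C|\lambda|$ in $L^1$. The first contributes at most $C|\lambda|$ in weak $L^1$, by the Calder\'on--Zygmund theorem applied after mollification. Thus
\[
\big|I_2\cap\{|N-c|>t\}\big|\le C|\lambda|/t\qquad\mbox{for all }t>0.
\]
Let $k$ be an integer nearest to $c$. Since $|N-c|\ge|k-c|$ everywhere, we get $|k-c|\le C|\lambda|$. Since $|N-c|\ge\frac12$ where $N\ne k$, we get $|I_2\cap\{N\ne k\}|\le C|\lambda|$. Finally, let $\xi\in C_c^1(I_2)$ be a cutoff function equal to $1$ on $I_1$. Using \eqref{eq:weak} and $(k-N)_+\le k\le C$,
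\[
\int\xi|N-k|=\int\xi(N-k)+2\int\xi(k-N)_+\le C|\lambda|.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:area}
If $|a|$, $\eta$ and $d_V([M],m[\Sigma])$ are sufficiently small, then
\[
|\F[M]-m\F[\Gamma]|\le C\eta^2e^{C\sqrt{|\log\eta|}},
\]
where the right side is read as $0$ if $\eta=0$.
\end{prop}
\begin{proof}
By \eqref{eq:N1} and Lemma \ref{lem:energy}, $|\F[M]-\int_\Gamma N\Phi|\le C\eta^2$. It remains to bound $\int_\Gamma|N-m|\Phi$.

Near each $p\in\Gamma$, write $\Gamma$ as a graph over a square of fixed small size in its tangent plane. Let $U_p$ be this graph, and let $U_p'$ be the part over the concentric square of a quarter the size. In these coordinates $\Div_\Gamma Y\,d\Ha=\partial_j(\sqrt{\det g}\,Y^j)\,dx$, and $\int_{U_p}N\le C$ by the area bound. So \eqref{eq:N2} and Lemma \ref{lem:integer} give integers $k_p$ with
\[
\int_{U_p'}|N-k_p|\le C\lambda_p,\qquad\mbox{where}\quad\lambda_p=(1+|p|)\int_{M\cap\pi^{-1}(U_p)}Q .
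\]
There is a $c_0>0$ so that $k_p=k_{p'}$ whenever $|p-p'|\le c_0$ and $\lambda_p,\lambda_{p'}\le c_0$. By Lemma \ref{lem:energy},
\begin{equation}\label{eq:lambda}
\lambda_p\le C\eta^2e^{|p|^2/4+C|p|}.
\end{equation}

Let $R$ be the largest radius, not exceeding $4\sqrt{|\log\eta|}$, such that $\lambda_p\le c_0$ for all $p\in\Gamma\cap B_R$. By \eqref{eq:lambda}, $R$ is large when $\eta$ is small, and
\begin{equation}\label{eq:R}
e^{-R^2/4}\le C\eta^2e^{CR}.
\end{equation}
If $p$ lies in a fixed compact set, then \eqref{eq:N1} and the closeness of $[M]$ to $m[\Sigma]$ show that $k_p=m$. As $\Gamma\cap B_R$ is connected, $k_p=m$ for all $p\in\Gamma\cap B_R$.

Cover $\Gamma\cap B_R$ by sets $U_p'$ with $p\in B_R$ such that the $U_p$ have bounded overlap. On each $U_p$ the weight $\Phi$ varies by a factor of at most $e^{CR}$. Hence
\[
\int_{\Gamma\cap B_R}|N-m|\,\Phi\le Ce^{CR}\int_MQ\,\Phi\le C\eta^2e^{CR}.
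\]
By the area bounds, the integral over $\Gamma\setminus B_R$ is at most $Ce^{-R^2/4+CR}$, and \eqref{eq:R} completes the proof. If $\eta=0$, then every $\lambda_p$ vanishes and $N=m$ almost everywhere.
\end{proof}

\section{A Rigidity Property of Almost Shrinkers}
We now show that, for the best choice of $\Gamma_a$, the quantity $\eta$ is controlled by $\phi$ alone. Write $\rho_a$ and $\hr_a$ to indicate the dependence on $a$.

\begin{prop}\label{prop:rigid}
There are $\beta>0$ and $C$ so that the following holds. Let $M$ be a smooth properly embedded surface satisfying \eqref{eq:class} and $d_V([M],m[\Sigma])<\beta$, and let $a$ minimize $\|\hr_a\|$ over $\mathcal B$. Then
\[
\|\hr_a\|+e(a)\le C\|\phi\|.
\]
Moreover, $a\to0$ as $d_V([M],m[\Sigma])\to0$.
\end{prop}

The genus bound cannot be dropped: there are non-flat embedded shrinkers of large genus that converge to a multiple of a plane; see for instance \cite{SZ}.

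\begin{proof}
Suppose $[M_i]\to m[\Sigma]$, and let $a_i$ be minimizers. Then $\|\hr_{a_i}\|\le\|\hr_0\|\to0$, where the norms are taken on $M_i$. Any limit $a$ of the $a_i$ therefore has $\Sigma\subset\Gamma_a$, and so $a_i\to0$. This proves the last claim.

If the inequality fails, there is such a sequence with $\eta_i>0$ and $\|\phi_i\|=o(\eta_i)$. In particular, $\eta_i\to0$. We pass to subsequences freely, and we identify $\Gamma_{a_i}$ with $\Sigma$ by means of $X_{a_i}$. Let $w_i=\rho_{a_i}/\eta_i$, a function on $M_i\cap\T$.

\emph{Step 1: No concentration.} Since $\hH=\phi-\frac12\xX^\perp$ on $M_i$, the integral of $|\hH|^2$ over a small ball is small for large $i$. By (a), $M_i\to\Sigma$ locally in the Hausdorff sense. So, on any compact set, $|\rho_{a_i}|<\sigma$ on $M_i$ for large $i$.

Apply (d) to $f=(\xi\hr)^2$, where $\xi$ is a cutoff function. Using Lemma \ref{lem:energy} and the inequality $|\phi|\hr^2\le\sigma|\phi|\hr$, we get, for every $R$ and all large $i$,
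\begin{equation}\label{eq:ui}
\int_{M_i\cap B_R}\big(w_i^4+|\nabla w_i|^2\big)\le C(R),\qquad\int_{M_i\setminus B_R}\hr_{a_i}^2\,\Phi\le\frac{C\eta_i^2}{R^2}.
\end{equation}

\emph{Step 2: Ordered sheets.} By (b), the total curvature measures of the $M_i$ converge to a Radon measure. Let $S$ be the locally finite set of points to which it gives mass at least $\eps_1$. Fix $p\in\Sigma\setminus S$. Take $r$ so small that (c) applies to $M_i$ in $B_r(p)$ for large $i$, and so that $\Sigma\cap B_{r'}(p)$ is a disk of area greater than $\frac34\pi r'^2$ for every $r'\le r$. Let $r_i\to r'$ be the radii given by (c).

Consider the components of $M_i\cap B_{r_i}(p)$ that meet $B_{r/8}(p)$. By (a), each has a definite amount of area in $B_{r/6}(p)$, and so their number is bounded. By Lemmas \ref{lem:energy}, \ref{lem:count} and \ref{lem:integer}, the counting function of each component converges in $L^1_{loc}(\Sigma\cap B_{r'}(p))$ to a constant integer $k$. By \eqref{eq:N1}, the lower area bound gives $k\ge1$ and the upper area bound in (c) gives $k\le1$. As $[M_i]\to m[\Sigma]$, there are exactly $m$ such components.

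Thus $p$ has a convex coordinate neighborhood $U$ over which $M_i$ is the disjoint union of $m$ relatively closed surfaces $D_{i,1},\dots,D_{i,m}$, whose counting functions converge to $1$ in $L^1(U)$. Let $G_i\subset U$ be the set of regular values of $\pi|_{M_i}$ at which all these functions equal $1$. The area of $U\setminus G_i$ tends to zero and, by \eqref{eq:N1}, so does the area of the part of $M_i$ above it. For $y\in G_i$, let $v_{i,l}(y)$ be the value of $w_i$ at the point of $D_{i,l}$ above $y$. Set $v_{i,l}=0$ off $G_i$.

Fix a vector $h$ in the coordinate plane. For almost every $y$ with $y,y+h\in G_i$, the strip $P_y=\pi^{-1}([y,y+h])$ is transverse to $M_i$. Then $D_{i,l}\cap P_y$ is a compact one-manifold with exactly two boundary points, so it contains an arc joining them. This has two consequences.

First, the arcs for different $l$ are disjoint and cross the rectangle $P_y$, so the numbers $v_{i,l}$ occur in the same order at $y$ and at $y+h$. We may therefore label the sheets so that $v_{i,1}\le\dots\le v_{i,m}$ almost everywhere.

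Second, $|v_{i,l}(y+h)-v_{i,l}(y)|\le\int_{D_{i,l}\cap P_y}|\nabla w_i|$. By the coarea formula and \eqref{eq:ui},
\[
\int_{\{y:\ y,\,y+h\in G_i\}}|v_{i,l}(y+h)-v_{i,l}(y)|\,dy\le C|h|.
\]
The $v_{i,l}$ are bounded in $L^4$ and $|U\setminus G_i|\to0$. Comparing them with their mollifications, we conclude that they subconverge in $L^2_{loc}(U)$.

The limits $v_1\le\dots\le v_m$ are limits of the ordered heights of $M_i$, so they agree on overlapping neighborhoods. By a diagonal argument they are defined on all of $\Sigma\setminus S$. The $L^4$ bound in \eqref{eq:ui} holds near $S$ as well. Hence, for $\xi\in C_c(\Real^3)$ and $j=0,1,2$,
\begin{equation}\label{eq:conv}
\int_{M_i}\xi\,w_i^j\longrightarrow\sum_{l=1}^m\int_\Sigma\xi\,v_l^j .
\end{equation}
The corresponding statement holds for each single sheet over $U$.

\emph{Step 3: The limit equation.} By Proposition \ref{prop:family}(3), we may assume that $\psi_{a_i}/\eta_i$ converges locally uniformly to a function $\psi_\infty$ of polynomial growth. Moreover, either $e(a_i)=o(\eta_i)$ and $\psi_\infty=0$, or $\psi_\infty$ is not orthogonal to $K$.

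Let $\xi\in C_c^\infty(\Sigma)$, regarded as a function on $\Gamma_{a_i}$ and extended by $\pi$, and let $Y=\xi\nu-\rho\nabla\xi$. In $\D Y$ the two terms $\nabla_M\xi\cdot\nabla_M\rho$ cancel. On the support of $\xi$ we have
\[
\D(\nabla\xi)=\Delta_\Gamma\xi-\tfrac12\xX\cdot\nabla_\Gamma\xi+O(|\rho|+\tau).
\]
Hence, by \eqref{eq:Dnu},
\[
\D Y=\xi\psi_{a_i}-\rho\,L_{\Gamma_{a_i}}\xi+O(Q).
\]
So \eqref{eq:fv} and Lemma \ref{lem:energy} give
\begin{equation}\label{eq:lin}
\Big|\int_D\Big(\xi\,\frac{\psi_{a_i}}{\eta_i}-w_i\,L_{\Gamma_{a_i}}\xi\Big)\Phi\Big|\le C(\xi)\Big(\eta_i+\frac{\|\phi_i\|}{\eta_i}\Big)\longrightarrow0.
\end{equation}
Here $D$ may be all of $M_i\cap\T$, or a single sheet $D_{i,l}$ if $\xi$ is supported in $U$.

Using single sheets, we find that $Lv_l=\psi_\infty$ on $\Sigma\setminus S$ for each $l$. Thus $u=v_m-v_1$ is a nonnegative solution of $Lu=0$ on the connected surface $\Sigma\setminus S$. If it is not identically zero, it is positive. Multiplying the equation by $f^2\Phi/u$ and integrating then gives
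\[
\int_\Sigma\big(|A|^2+\tfrac12\big)f^2\,\Phi\le\int_\Sigma|\nabla f|^2\,\Phi\qquad\mbox{for all }f\in C_c^\infty(\Sigma\setminus S).
\]
Points have zero capacity and $\F[\Sigma]<\infty$, so we may let $f\to1$ in $H^1(\Phi)$. This is impossible. Therefore all the $v_l$ equal a single function $v$.

Now use \eqref{eq:lin} with $D=M_i\cap\T$. By \eqref{eq:conv}, $Lv=\psi_\infty$ holds in the sense of distributions on all of $\Sigma$. By \eqref{eq:ui} and \eqref{eq:conv}, $v\in L^2(\Phi)$. Test the equation with $\chi(\xX/R)\,b$, where $b\in K$ and $\chi$ is a cutoff function, and let $R\to\infty$. Since $b\in H^1(\Phi)$, we obtain $\psi_\infty\perp K$. It follows that
\[
e(a_i)=o(\eta_i),\qquad\psi_\infty=0,\qquad v\in K.
\]
In particular, $\|\hr_{a_i}\|/\eta_i\to1$.

\emph{Step 4: A better reference surface.} Let $a_i'=a_i+\eta_iv$, which lies in $\mathcal B$ for large $i$. Extend $v$ continuously off $\Sigma$. By Proposition \ref{prop:family}(2), uniformly on the part of $M_i$ in any compact set,
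\[
\rho_{a_i'}/\eta_i=w_i-v+o(1).
\]
So \eqref{eq:conv} gives $\int_{M_i\cap B_R}\hr_{a_i'}^2\Phi=o(\eta_i^2)$ for each $R$. Proposition \ref{prop:family}(2) also gives
\[
\hr_{a_i'}\le\hr_{a_i}+C\eta_i(1+|\xX|)^C
\]
everywhere. By \eqref{eq:ui} and the area bound, the integral over $M_i\setminus B_R$ is then at most $C\eta_i^2/R^2$. Hence $\|\hr_{a_i'}\|=o(\eta_i)$, which contradicts the minimality of $a_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loj}]
As $\F[M]\le C\Lambda$, we may assume that $\|\phi\|$ is small. Take $a$ from Proposition \ref{prop:rigid}, so that $\eta\le C\|\phi\|$. Since $\alpha<1$, Proposition \ref{prop:area} and Proposition \ref{prop:family}(4) give
\[
|\F[M]-m\F[\Sigma]|\le|\F[M]-m\F[\Gamma_a]|+m|\F[\Gamma_a]-\F[\Sigma]|\le C\eta^{1+\alpha}\le C\|\phi\|^{1+\alpha}.\qedhere
\]
\end{proof}

\section{Uniqueness}
After a translation in spacetime, the singular point in question, if any, is $(0,0)$. The rescaled flow is $M^s=e^{s/2}M_{-e^{-s}}$. It moves with normal velocity $\phi$, and its slices satisfy \eqref{eq:class}. Tangent flows at the singular point correspond to limits of $[M^s]$ as $s\to+\infty$, and tangent flows at $-\infty$ to limits as $s\to-\infty$. Theorem \ref{thm:main} is therefore contained in the following statement.

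\begin{prop}\label{prop:unique}
Let $\Sigma$ and $\alpha$ be as in Theorem \ref{thm:loj}. Suppose that $[M^{s_j}]\to m[\Sigma]$ for a sequence $s_j\to+\infty$, or for a sequence $s_j\to-\infty$. Then, as $s$ tends to the same limit,
\[
d_V([M^s],m[\Sigma])\le C|s|^{-\frac\alpha{1-\alpha}}.
\]
\end{prop}
\begin{proof}
Let $E(s)=\F[M^s]-m\F[\Sigma]$. By the monotonicity formula, $E'=-\|\phi\|^2$. So $E$ has one sign and tends to $0$ at the end in question. If $|f|+|\nabla f|\le1$, then
\[
\Big|\frac d{ds}\int_{M^s}f\,\Phi\Big|=\Big|\int_{M^s}\big(\nabla f\cdot\phi-f|\phi|^2\big)\Phi\Big|\le C\|\phi\|+\|\phi\|^2 .
\]

Suppose that $d_V([M^s],m[\Sigma])<\beta$ for $s'\le s<s''$. On this interval Theorem \ref{thm:loj} gives
\begin{equation}\label{eq:ode}
|E|^{\frac1{1+\alpha}}\le C\|\phi\|,\qquad\mbox{and so}\qquad\|\phi\|\le C|E'|\,|E|^{-\frac1{1+\alpha}}
\end{equation}
wherever $E\ne0$. Almost everywhere on the set $\{E=0\}$ we have $\phi=0$. Integrating, and using that $E$ is bounded, we get
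\begin{equation}\label{eq:length}
d_V([M^{s'}],[M^{s''}])\le C\max\{|E(s')|,|E(s'')|\}^{\frac\alpha{1+\alpha}}.
\end{equation}

Let $I$ be a half-line, containing $s_j$ for all large $j$, on which the right side of \eqref{eq:length} is less than $\beta/2$. For large $j$ we have $d_V([M^{s_j}],m[\Sigma])<\beta/2$. By \eqref{eq:length} and continuity, the flow then stays within distance $\beta$ of $m[\Sigma]$ on $I\cap[s_j,\infty)$. So \eqref{eq:ode} and \eqref{eq:length} hold on a half-line: on $[s_j,\infty)$ in the first case and, letting $j\to\infty$, on all of $I$ in the second.

Apply \eqref{eq:length} to the pair $s$, $s_j$ and let $j\to\infty$. This gives
\[
d_V([M^s],m[\Sigma])\le C|E(s)|^{\frac\alpha{1+\alpha}}.
\]
By \eqref{eq:ode} we have $|E'|\ge c|E|^{2/(1+\alpha)}$. Hence $|E(s)|\le C|s|^{-(1+\alpha)/(1-\alpha)}$, and the estimate follows.
\end{proof}

For multiples of the cylinder, the rate obtained is $1/|s|$.

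\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $m[\sqrt{-t}\,\Sigma]$ be a tangent flow at $-\infty$. If the flow has genus zero, then so does $\Sigma$. By Brendle's classification \cite{Bre}, $\Sigma$ is a plane, a sphere or a cylinder.

Suppose instead that $M_t=M_0+t\mathbf v$ with $\mathbf v\ne0$. On the rescaled flow $\lambda M_{t/\lambda^2}$, translation by $c\mathbf v$ has the same effect as shifting time by $c\lambda$. Letting $\lambda\to0$ shows that $\Sigma$ is invariant under translations in the direction $\mathbf v$. So $\Sigma$ is the product of a line with an embedded self-shrinking curve, and it is a plane or a cylinder by \cite{AL}. If $\mathbf v=0$, then $\Sigma$ is a smooth cone, and hence a plane. In every case Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
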